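\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Beyond the $W^{2,\varepsilon}$ exponent]{Hessian integrability and partial regularity\\ beyond the $W^{2,\varepsilon}$ exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that viscosity solutions of $F(D^2u)=0$ are more regular than the $W^{2,\varepsilon}$ theory for supersolutions can detect. Here $F$ is any uniformly elliptic operator, with ellipticity ratio $K$. The optimal exponent for supersolutions has order $K^{1-n}$. For solutions in dimension $n\ge3$, the Hessian is integrable with the exponent
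$$
c(n)\,K^{-\frac{n-1}{2}}/\log(2K).
$$
For $n\ge 8$, solutions are twice differentiable outside a set of Hausdorff codimension at least $c(n)K^{-3(n+1)/4}$. This improves the Armstrong--Silvestre--Smart partial regularity theorem by a power of $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a fully nonlinear operator is neither convex nor concave, the basic source of second order information is the $W^{2,\varepsilon}$ estimate of Lin \cite{Lin} and Caffarelli \cite{Caff,CC}. It applies to every supersolution of $\mathcal M^-_{\lambda,\Lambda}(D^2u)\le0$, and states that the opening of the paraboloids touching $u$ from below is locally in $L^\varepsilon$. We write $K=\Lambda/\lambda$, and $\varepsilon(n,K)$ for the supremum of the admissible exponents.

Interest in the size of this exponent comes from the equation
\begin{equation}\label{eq}
F(D^2u)=0\quad\text{in }B_1\subset\mathbb R^n,
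\end{equation}
where $\lambda\tr H\le F(X+H)-F(X)\le\Lambda\tr H$ whenever $H\ge0$. Its solutions can be singular \cite{NTV}. Armstrong, Silvestre and Smart \cite{ASS} applied the $W^{2,\varepsilon}$ estimate to the derivatives of $u$ and proved, for $F$ of class $C^1$, that the singular set has dimension at most
\begin{equation}\label{ASS}
n-\varepsilon(n,K).
\end{equation}
Chu \cite{Chu} obtained the same bound, with no smoothness of $F$, for the set where $u$ is not twice differentiable. See \cite{GH} for other extensions.

Efforts to improve \eqref{ASS} have therefore concentrated on $\varepsilon(n,K)$. After the polynomial bound of Le \cite{Le}, Mooney \cite{Mooney} showed that $\varepsilon(n,K)\ge c(n)K^{1-n}$. Nascimento and Teixeira improved the constant \cite{NT1}, came within $81\%$ of the value $\varepsilon(2,K)=2/(K+1)$ conjectured in \cite{ASS} (see \cite{NT2}), and recently proved that conjecture \cite{NT3}. In higher dimensions these bounds all have the order $K^{1-n}$, and a short construction, given in Section \ref{sec-ex}, shows that this order cannot be raised.

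\begin{proposition}\label{barrier}
For $n\ge2$ one has $\varepsilon(n,K)\le C(n)K^{1-n}$.
\end{proposition}

The question is then whether $K^{1-n}$ is also the true order for solutions of \eqref{eq}. We show that it is not, either for the Hessian or for the singular set. Let $\Theta(x)$ be the least $A\in[0,\infty]$ such that $|u-\ell|\le A|\cdot-x|^2$ in $B_1$ for some affine function $\ell$.

\begin{theorem}\label{T1}
Let $n\ge3$ and $F(0)=0$, and let $u\in C(\overline B_1)$ satisfy $|F(D^2u)|\le\sigma$ in the viscosity sense. Then, for all $t>0$,
$$
\big|\{x\in B_{1/2}:\Theta(x)>t(\|u\|_{L^\infty}+\sigma/\lambda)\}\big|\le C(n,K)\,t^{-q},
\qquad q=\frac{c(n)}{K^{\frac{n-1}2}\log(2K)}.
$$
\end{theorem}

\begin{theorem}\label{T2}
Let $n\ge8$ and let $u$ be a viscosity solution of \eqref{eq}. The set $\Sigma$ of points where $u$ has no second order Taylor expansion satisfies
$$
\dim_{\mathrm H}\Sigma\le n-c(n)\,K^{-\frac34(n+1)}.
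$$
If $F\in C^1$ and $DF$ is uniformly continuous, then $\Sigma$ is relatively closed and $u$ is locally $C^{2,\alpha}$ outside $\Sigma$, for every $\alpha<1$.
\end{theorem}

Up to the logarithm, the exponent in Theorem \ref{T1} is the square root of the optimal exponent for supersolutions. Since $\frac34(n+1)<n-1$ for $n\ge8$, the codimension in Theorem \ref{T2} exceeds $\varepsilon(n,K)$ by a power of $K$. Thus \eqref{ASS} is not sharp for large $K$, even with the optimal $\varepsilon$. We do not know whether the powers $\frac12(n-1)$ and $\frac34(n+1)$ are optimal, or whether \eqref{ASS} can be improved for $3\le n\le7$.

Let us describe the ingredients of the proofs. In the method of sliding paraboloids of Cabr\'e \cite{Cabre} and Savin \cite{Savin}, the Jacobian at a contact point can be as large as $K^{n-1}$. For \eqref{eq}, however, the \emph{difference} of any two Hessians satisfies Pucci's inequalities. So a Hessian found at an upper contact point can be used as the shape of the paraboloids slid from below, and the loss $K^{n-1}$ is shared between two contact sets. This gives Theorem \ref{T1}.

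Theorem \ref{T2} does not follow from Theorem \ref{T1}, because the Hessian may stay bounded near a singular point, and may be almost constant over long ranges of scales. We first prove a packing estimate for the cubes where a solution is at a fixed distance from the quadratic polynomials. It uses contact sets in doubled variables, which also appear, for another purpose, in \cite{AS}. We then cut out the nearly quadratic ranges of scales by gluing rescaled pieces of $u$, and apply the packing estimate to the glued function. The count is completed with local entropies, a tool from the theory of porous sets \cite{Shm}.

\section{Preliminaries}

Dividing $F$ by $\lambda$, we take $\lambda=1$ and $\Lambda=K$. Enlarging $K$, we assume that it exceeds a large dimensional constant. The constants $c,C>0$ depend only on $n$. Differential inequalities are meant in the viscosity sense \cite{CC,CIL}. Our class of operators is invariant under $F\mapsto F(\cdot+H)$ and $F\mapsto F(t\,\cdot)/t$, $t\ne0$. We may therefore subtract quadratic polynomials from a solution, multiply it by a constant, and rescale it by $v\mapsto r^{-2}v(r\,\cdot)$.

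Recall that $F(X)-F(Y)\ge\mathcal M^-(X-Y)$, where $\mathcal M^-(H)=\tr H^+-K\tr H^-$. Suppose that $X-Y\ge-a\Id$ and $F(X)-F(Y)\le a$. Then $\tr(X-Y)^+\le(nK+1)a$, and the least eigenvalue of $X-Y$ is at most $a$. Hence
\begin{equation}\label{alg}
|X-Y|\le CKa,\qquad \det(X-Y+a\Id)\le CK^{n-1}a^n .
\end{equation}

For a cube $Q$ of side $r_Q$, let $tQ$ be its concentric dilate, and put
$$
e_v(Q)=r_Q^{-2}\min_{\deg P\le2}\|v-P\|_{L^\infty(Q)}.
$$
We call $P_Q$ a minimizer. If $Q'$ is a dyadic child of $Q$, then
\begin{equation}\label{child}
e_v(Q')\le4e_v(Q),\qquad |D^2P_{Q'}-D^2P_Q|\le Ce_v(Q).
\end{equation}
If $|F(D^2v)|\le1$ and $e_v(Q)\le3$, touching $v-P_Q$ by paraboloids from both sides gives $|F(D^2P_Q)|\le CK$. We fix the usual $3^n$ shifted dyadic grids, so that every ball lies in a cube of comparable size from one of them.

We use two classical facts about $C^{1,1}$ functions.

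\smallskip
\noindent\emph{Whitney's theorem} \cite[Chapter VI]{Stein}. Let affine functions $\ell_x$ be attached to the points of a compact set, with $|\ell_x-\ell_{x'}|\le\mu|x-x'|^2$ on $B_{|x-x'|}(x)$. Then there is $g\in C^{1,1}(\mathbb R^n)$, tangent to $\ell_x$ at each $x$, with $|D^2g|\le C\mu$.

\smallskip
\noindent\emph{Dorronsoro's estimate} \cite{Dor}, in localized form. For $g\in C^{1,1}(\mathbb R^n)$ and a dyadic cube $R$,
\begin{equation}\label{dor}
\sum_{I\subset R\text{ dyadic}}r_I^{-4}\min_{\deg P\le2}\int_{CI}|g-P|^2\le C\|D^2g\|_{L^\infty}^2|R|.
\end{equation}

The next two lemmas are versions of known estimates in which the dependence on $K$ is explicit. The first follows Ishii and Lions \cite{IL}.

\begin{lemma}\label{lip}
If $|F(D^2v)|\le K$ and $\operatorname{osc}v\le1$ in $B_1$, then $v$ is $C\sqrt K$-Lipschitz in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $s_0=c/\sqrt K$, $\psi(s)=2s/s_0-s^2/s_0^2$ and $z\in B_{1/2}$. Consider
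$$
v(x)-v(y)-\psi(|x-y|)-16|x-z|^2,\qquad |x-z|\le\tfrac14,\quad|x-y|\le s_0 .
$$
A positive maximum would be interior, with $x\ne y$. The theorem of sums \cite[Theorem 3.2]{CIL} would then give $X,Y$ with $F(X)-F(Y)\ge-2K$ and $X-Y\le33\,\Id$, such that $X-Y$ has an eigenvalue at most $33-8/s_0^2$. This contradicts ellipticity if $c$ is small. Taking $x=z$ gives the result.
\end{proof}

We say that $v$ is \emph{touched from below in $Q$ at $x$ with opening $b$} if $v-\ell\ge-b|\cdot-x|^2$ in $Q$ for an affine $\ell$ with $\ell(x)=v(x)$. Touching from above is defined symmetrically.

\begin{lemma}\label{two}
Let $b\ge1$ and $|F(0)|\le Kb$, and suppose that $|v|\le b$ and $|F(D^2v)|\le b$ in a unit cube $Q$. If $v$ is touched from either side in $Q$ at $x$ with opening $b$, and $\dist(x,\partial Q)\ge c$, then
$$
|v-\ell|\le K^{CK}b\,|\cdot-x|^2\quad\text{in }Q.
$$
\end{lemma}

\begin{proof}
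Take $b=1$, with contact from below. Since $|D\ell|\le C$, only points near $x$ matter. For small $r$, the function $V=r^{-2}(v-\ell)(x+r\,\cdot)+4$ is nonnegative in $B_2$, with $V(0)=4$. We must show that $V\le K^{CK}$ in $B_{1/4}$.

Let $\beta=nK$ and let $y_0$ maximize $(\frac12-|y|)^\beta V(y)$ over $\overline B_{1/2}$. Put $d=\frac12-|y_0|$ and $m=V(y_0)$. It suffices to prove $d^\beta m\le K^{CK}$, so we may assume $m\ge1$. We have $V\le4m$ in $B_{d/\beta}(y_0)$. By Lemma \ref{lip}, $V\ge m/2$ in $B_\rho(y_0)$, where $\rho=cdK^{-3/2}$. Since $\mathcal M^-(D^2V)\le2K$ and $\mathcal M^-(D^2|y|^{-\beta})\ge0$, comparison gives
$$
V(y)\ge\tfrac m2\rho^\beta\big(|y-y_0|^{-\beta}-1\big)-K\big(1-|y-y_0|^2\big)\quad\text{in }B_1(y_0)\setminus B_\rho(y_0).
$$
Whether or not $0\in B_\rho(y_0)$, we conclude that $m\rho^\beta\le2(4+K)$.
\end{proof}

Let $A$ be a compact set of contact points as in Lemma \ref{two}. By Whitney's theorem there is $g\in C^{1,1}$ with $|v-g|=O(\dist(\cdot,A)^2)$. Thus $Dv=Dg$ on $A$. Moreover, at almost every point of $A$ the function $v$ has a second order expansion with $D^2v=D^2g$, and this matrix satisfies the differential inequalities. This justifies our uses of the area formula.

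\section{A square root measure estimate}

\begin{lemma}\label{meas}
Let $F(0)=0$, and suppose that $|v|\le1$ and $|F(D^2v)|\le1$ in the unit cube $Q$ centered at the origin. Let $G$ be the set of points of $\overline B_{1/4}$ at which $v$ has a second order expansion and is touched in $Q$, from either side, with opening $CK$. Then
$$
|G|\ge c\qquad\text{or}\qquad\big|G\cap\{|D^2v|>1\}\big|\ge cK^{-\frac{n-1}2}.
$$
\end{lemma}

\begin{proof}
Let $a=256$ and $a\Id\le B\le CK\Id$. For $z\in\overline B_{1/8}$, the minimum of $v(x)+\frac12B(x-z)\cdot(x-z)$ over $\overline Q$ is attained in $\overline B_{1/4}$, and there $z=x+B^{-1}Dv(x)$. Almost every minimizer lies in $G$ and satisfies $B+D^2v\ge0$. By the area formula, the integral of $\det(B+D^2v)/\det B$ over the minimizers is at least $|B_{1/8}|$. Where $|D^2v|\le1$, the integrand is at most $2^n$. So if $|G|$ is small, there is $G_B\subset G\cap\{|D^2v|>1\}$ on which $B+D^2v\ge0$ and
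\begin{equation}\label{abp}
\int_{G_B}\det(B+D^2v)\ge c\det B .
\end{equation}

Apply this first to $-v$ with $B=a\Id$, and call the resulting set $G^+$. At some point of $G^+$, the Hessian $Y$ of $v$ satisfies
$$
Y\le a\Id,\qquad \det(a\Id-Y)\ge c/|G^+|.
$$
By \eqref{alg}, $|Y|\le CK$. We may thus apply \eqref{abp} to $v$ with $B=2a\Id-Y$. On $G_B$ the Hessian $X$ of $v$ satisfies $X-Y\ge-2a\Id$ and $F(X)-F(Y)\le2$. Hence $\det(B+X)\le CK^{n-1}$, by \eqref{alg}. It follows that
$$
|G_B|\,|G^+|\ge cK^{1-n},
$$
and one of the two sets is as large as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Normalize $\|u\|_{L^\infty}+\sigma\le1$. Fix a cube $Q_0\Subset B_1$ of side comparable to $1$ in one of the grids. Let $\theta(Q)=r_Q^{-2}\min_\ell\|u-\ell\|_{L^\infty(Q)}$, with $\ell$ affine, and let $\Theta_0(x)$ be the supremum of $\theta(Q)$ over dyadic cubes with $x\in Q\subset Q_0$.

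For $t\ge t_0:=1+\theta(Q_0)$, the set $\{\Theta_0>t\}$ is the union of the maximal cubes with $\theta>t$, and these satisfy $\theta\le4t$. In each of them apply Lemma \ref{meas} to $(u-\ell)/4t$, rescaled. On the resulting set $G$ we have $\Theta_0\le K^{CK}t$ by Lemma \ref{two}, and $|D^2u|\le CK^2t$ by \eqref{alg}. Therefore
$$
|\{\Theta_0>t\}|\le C\big|\{t<\Theta_0\le K^{CK}t\}\big|+CK^{\frac{n-1}2}\big|\{\Theta_0>t,\ t<|D^2u|\le CK^2t\}\big| .
$$
Let $m_j=|\{\Theta_0>2^jt_0\}|$, and sum over $t=2^jt_0$, $j\ge k$. The two families of sets on the right have overlaps at most $CK\log K$ and $C\log K$, respectively. Since $n\ge3$,
$$
\sum_{j\ge k}m_j\le A\,m_k,\qquad A=CK^{\frac{n-1}2}\log K .
$$
Each tail of the series is thus at most $1-1/A$ times the previous one, and $m_k\le A2^{-k/A}|Q_0|$.

Finally, summing the differences of the affine approximations at consecutive scales shows that, in $B_{1/2}$, $\Theta\le C+C\max\Theta_0$. The maximum is over finitely many cubes $Q_0$ from the $3^n$ grids.
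\end{proof}

\section{A packing estimate}

From now on $n\ge8$. Fix $\delta_0=2^{-m_0}\le1/(200n)$, depending only on $n$. Write $c_0=\delta_0^8$ and $S^-=(1-2\delta_0)S$.

\begin{proposition}\label{pack}
There is $M=K^{CK}$ with the following property. Let $U\in C(\overline Q)$ satisfy $|F(D^2U)|\le1/K$ in a cube $Q$. Let $\mathcal F$ be a finite family of dyadic subcubes $S$ with
$$
e_U(S)\le3,\qquad e_U(S^-)\ge c_0/2 .
$$
Let $Z$ be the set of points $x$ lying in some $S\in\mathcal F$ such that $e_U(T)\le M$ for all dyadic $T$ with $x\in T\subset S$. Then
$$
\sum_{S\in\mathcal F}|S|\le K^{\frac{3n}4-\frac25}|Z| .
$$
\end{proposition}

\begin{proof}
We attach a large subset of $Z$ to each $S$, and then bound the overlap of these subsets. While working with a fixed $S$, we rescale it to a unit cube and put $v=U-P_S$. We modify $F$ accordingly, so that $|F(0)|\le CK$. Let $\gamma=1/(100n)$ and $S^\circ=(1-\delta_0)S$. By Lemma \ref{lip}, $v$ is $C\sqrt K$-Lipschitz in $(1-\delta_0/2)S$.

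\medskip
\noindent\emph{Step 1: the scale at which $v$ oscillates.}
Let $d(x)=\dist(x,\partial S^\circ)$, and let $(x_0,y_0)$ maximize
\begin{equation}\label{weight}
d(x)\frac{|v(x)-v(y)|}{|x-y|^\gamma},\qquad x\in S^\circ,\quad 0<|x-y|\le\frac{d(x)}{24}.
\end{equation}
Put $d=d(x_0)$, $w=|x_0-y_0|$ and $\omega=|v(x_0)-v(y_0)|$. Changing the sign of $v$ if necessary, assume $v(y_0)>v(x_0)$. The maximum is at least $c$, because $\operatorname{osc}_{S^-}v\ge c$. Since $\omega\le C\min\{1,\sqrt Kw\}$, this yields
\begin{equation}\label{sizes}
d\ge cK^{-\gamma/2},\qquad w\ge cK^{-\frac12-\gamma},\qquad cK^{-\gamma}\le\omega\le6 .
\end{equation}
By maximality,
\begin{equation}\label{hold}
|v(x)-v(y)|\le2\omega\,(|x-y|/w)^\gamma\quad\text{if }x\in B_{d/2}(x_0),\ |x-y|\le d/48 .
\end{equation}

\medskip
\noindent\emph{Step 2: contact pairs.}
Set $a=1000\,\omega/d^2$ and $b=K^{1+3\gamma}$, so that $cK^{-\gamma}\le a\le b/K$. Let $c_1$ be a small dimensional constant. For $z\in\overline B_{c_1d}(x_0)$ and $h\in\overline B_{c_1w}(y_0-x_0)$, minimize
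$$
\Phi(x,y)=v(x)-v(y)+\frac a2|x-z|^2+\frac b2|y-x-h|^2
$$
over $D=\{|x-x_0|\le d/4,\ |y-x|\le3w\}$. Let $\mathcal C_S$ be the compact set of all minimizers, and let $G_S\subset\overline B_{3d/8}(x_0)$ be the union of its two projections.

By \eqref{hold}, $\Phi(x_0,x_0+h)\le-\omega/2$, and $|v(x)-v(y)|\le12\omega$ on $D$. Also $bw^2\ge cK^\gamma$. So every minimizer satisfies
\begin{equation}\label{mini}
v(y)-v(x)\ge\omega/2,\qquad|x-z|<d/5,\qquad|y-x-h|<w .
\end{equation}
In particular, we may move $x$ and $y$ by $w/4$ without leaving $D$. Hence $v$ is touched from below at $x$, and from above at $y$, with opening $b$ in balls of radius $w/4$. The contact holds in all of $S$, since the slopes are at most $C\sqrt K$, and $bs^2\ge C+C\sqrt Ks$ for $s\ge w/4$. By Lemma \ref{two}, $G_S\subset Z$ up to a null set, for a suitable $M=K^{CK}$.

For matrices with $F(X)-F(Y)\le2/K$, consider the quadratic form
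$$
\mathcal Q(\xi,\eta)=X\xi\cdot\xi-Y\eta\cdot\eta+a|\xi|^2+b|\eta-\xi|^2 .
$$
We claim that
\begin{equation}\label{form}
\mathcal Q\ge-2a(|\xi|^2+|\eta|^2)\quad\Longrightarrow\quad|X|+|Y|\le Cb .
\end{equation}
Indeed, taking $\xi=\eta$ and using \eqref{alg} gives $|X-Y|\le CKa\le Cb$. Taking $\eta=0$ gives $X\ge-Cb\,\Id$, and taking $\xi=0$ gives $Y\le Cb\,\Id$.

At almost every point of $\mathcal C_S$ we have $\mathcal Q\ge0$, with $X=D^2v(x)$ and $Y=D^2v(y)$. The map $(x,y)\mapsto(z,h)$ has Jacobian $(ab)^{-n}\det\mathcal Q$. In the variables $(\xi,\eta-\xi)$, the diagonal blocks of $\mathcal Q$ are $X-Y+a\Id$ and $b\Id-Y$. By Fischer's determinant inequality, \eqref{alg} and \eqref{form}, the Jacobian is at most $CK^{n-1}$. Thus
\begin{equation}\label{pairs}
|\mathcal C_S|\ge c\,(dw)^nK^{1-n}.
\end{equation}

\medskip
\noindent\emph{Step 3: $v$ is $C^{1,1}$ on the slices of $\mathcal C_S$.}
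Let $A$ be a slice of $\mathcal C_S$, obtained by fixing either $x$ or $y$. We show that on every compact subset of $A$ of diameter at most $K^{-2}/2$, the function $v$ agrees to first order with some $g$ satisfying $|D^2g|\le Cb$. The barrier is adapted from \cite[Lemma 3.3]{CC}.

Let $W(x,y)=v(x)-v(y)+\frac a2|x|^2+\frac b2|y-x|^2$. Each $\zeta\in\mathcal C_S$ has an affine function $\ell_\zeta\le W$ on $D$, with equality at $\zeta$. Put $\Gamma=\sup_\zeta\ell_\zeta$. By Whitney's theorem, applied on the slice, it suffices to prove that
$$
\Gamma-\ell_\zeta\le C_2br^2=:\mu\quad\text{in }B_r(\zeta),\quad\text{for }r\le K^{-2},
$$
with $C_2$ a large dimensional constant.

Suppose not, and move $\zeta$ to the origin. The convex function $\Gamma-\ell_\zeta$ attains its maximum over $\overline B_r$ at a point $r\mathbf n$, $|\mathbf n|=1$. It is then at least $\mu$ on the hyperplane $\{p\cdot\mathbf n=r\}$. Consider
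$$
\phi(p)=\frac\mu{4r^2}(p\cdot\mathbf n+r)^2-\frac a2|p|^2\quad\text{on }\{|p\cdot\mathbf n|\le r,\ |p|^2\le2\mu/a\}.
$$
This region lies in $B_{w/4}\subset D$. We have $\phi\le W-\ell_\zeta$ on its boundary, and $\phi(0)>0$. So $W-\ell_\zeta-\phi$ has an interior minimum. The theorem of sums gives $X,Y$ with $F(X)-F(Y)\le2/K$ and
$$
\mathcal Q\ge\frac\mu{2r^2}\,\mathbf n\otimes\mathbf n-2a\Id .
$$
By \eqref{form}, $\mu\le Cbr^2$. This is a contradiction for large $C_2$.

\medskip
\noindent\emph{Step 4: $v$ is not quadratic near $G_S$.}
We define a power of two $\rho=\rho_S\le1$ with
\begin{equation}\label{rho}
\rho\ge cK^{-\frac12-\gamma},\qquad dw\ge cK^{-\gamma}\rho,
\end{equation}
and with the following property. If $x\in G_S$ and $I=I(S,x)$ is the dyadic cube of side $\rho r_S$ containing $x$, then for every quadratic $P$,
\begin{equation}\label{curved}
\big|\{|U-P|\ge\vartheta r_I^2\}\cap CI\cap S^\circ\big|\ge c|I|,\qquad\vartheta=cK^{-\gamma}\rho^{-2}.
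\end{equation}
We use a consequence of compactness. If functions on a fixed ball or cube are bounded in $C^\gamma$ and stay at uniform distance at least $c$ from the quadratics, then each of them differs from every quadratic by at least $c'$ on a set of measure $c'$.

Let $R_0$ be a large dimensional constant. If $R_0w>d/100$, take $\rho=1$. The maximum in \eqref{weight} is then at most $C$, so $v$ is bounded in $C^\gamma(S^-)$. Now \eqref{curved} follows from $e_U(S^-)\ge c_0/2$.

Otherwise take $\rho\in(w/2,w]$, and consider $(v(x+w\,\cdot)-v(x))/\omega$ on $B_{R_0}$. By \eqref{hold} its $C^\gamma$ seminorm is at most $2$. By \eqref{mini} its oscillation on $\overline B_3$ is at least $1/2$. A quadratic within $1/8$ of it would have gradient at most $CR_0^{\gamma-1}$, which is impossible for large $R_0$. This gives \eqref{curved}. In both cases \eqref{rho} follows from \eqref{sizes}.

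\medskip
\noindent\emph{Step 5: the overlap.}
There are at most $C\log K$ values of $\rho$, so we consider only the cubes of $\mathcal F$ with one given value. Fix such an $S$, normalized as before, and a slice $A$ of $\mathcal C_S$. Let $\mathcal I$ be the family of the cubes $I(T,x)$, where $T\subset S$ and $x\in A\cap G_T$. Each $I\in\mathcal I$ determines its $T$. We claim that for every dyadic $R\subset S$,
\begin{equation}\label{carl}
\sum_{I\in\mathcal I,\ I\subset R}|I|\le CK^{2+8\gamma}\rho^4|R| .
\end{equation}
By \eqref{rho}, the factor on the right exceeds $\log K$. We may therefore discard $C\log K$ generations and assume $r_R\le K^{-3}$. Let $g$ be given by Step 3 for $A\cap\overline{CR}$, with $C$ large.

Let $I=I(T,x)\subset R$. Since $v$ is touched at $x\in T^\circ$ with opening $b$, the matrix $D^2(P_T-P_S)$ is bounded on one side by $Cb$. By \eqref{alg}, its norm is at most $CKb$. Lemma \ref{lip} and the equality $Dv(x)=Dg(x)$ then show that $v-g$ is $K^3r_T$-Lipschitz in $(1-\delta_0/2)T$.

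By \eqref{curved}, one of two things happens. The first possibility is
$$
\min_{\deg P\le2}\int_{CI}|g-P|^2\ge c\,\vartheta^2r_I^4|I| .
$$
By \eqref{dor}, these cubes have total measure at most $Cb^2\vartheta^{-2}|R|$, which is of the size in \eqref{carl}. The second possibility is that $|v-g|\ge\vartheta r_I^2/2$ on a subset of $CI\cap T^\circ$ of measure $c|I|$. The Lipschitz bound gives $K^{-4}r_I\le\dist(\cdot,A)\le Cr_I$ on this subset. Such subsets have overlap at most $C\log K$, so these cubes have total measure at most $C|R|\log K$. This proves \eqref{carl}.

Put $N_0=K^{2+9\gamma}\rho^4$. By \eqref{carl} and the John--Nirenberg lemma for Carleson families, the points in more than $N_0$ cubes of $\mathcal I$ have measure at most $Ce^{-cK^\gamma}\le K^{-3n}$. Let $G_S'$ be the set of points of $G_S$ that belong to at most $N_0$ of the sets $G_T$, $T\subset S$. We have just shown that $|A\setminus G_S'|\le K^{-3n}$ for every slice $A$. By Fubini's theorem, \eqref{pairs} and \eqref{rho},
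$$
|G_S'|^2\ge|\mathcal C_S|-2K^{-3n}\ge cK^{-n\gamma}\rho^nK^{1-n}.
$$

A point belongs to at most $N_0$ of the sets $G_S'$, as one sees by considering the largest such $S$. Returning to the original scale, and using $n\ge8$ and \eqref{rho}, we obtain
$$
\sum_{\rho_S=\rho}|S|\le CN_0\,K^{\frac{n-1}2+\frac{n\gamma}2}\rho^{-\frac n2}|Z|\le CK^{\frac{3n}4-\frac12+(n+5)\gamma}|Z| .
$$
Summing over $\rho$ completes the proof.
\end{proof}

\section{Gluing and entropy}

Two solutions that are uniformly close can be joined, at the price of a small right-hand side. No closeness of their Hessians is needed.

\begin{lemma}\label{glue}
Let $u_1,u_2\in C(\overline R)$ solve $F(D^2u_i)=0$ in a cube $R$, with $|u_1-u_2|\le\tau r_R^2$, and let $0<\delta<1/4$. There is $U\in C(\overline R)$, equal to $u_1$ near $\partial R$ and to $u_2$ in $(1-2\delta)R$, such that
$$
|U-u_1|\le2\tau r_R^2,\qquad|F(D^2U)|\le CK\tau\delta^{-2}.
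$$
\end{lemma}

\begin{proof}
Take $r_R=1$. Let $\chi\in C_c^\infty(R;[0,1])$ equal $1$ in $(1-2\delta)R$, with $|D^2\chi|\le C\delta^{-2}$. Put
\begin{align*}
U^-&=\max\{u_1-2\tau\chi,\ u_2-2\tau(1-\chi)\},\\
U^+&=\min\{u_1+2\tau\chi,\ u_2+2\tau(1-\chi)\}.
\end{align*}
Then $U^-\le U^+$. Both functions equal $u_1$ near $\partial R$ and $u_2$ in $(1-2\delta)R$. Moreover $F(D^2U^-)\ge-\sigma$ and $F(D^2U^+)\le\sigma$, with $\sigma=CK\tau\delta^{-2}$. By Perron's method \cite{CIL,IL}, solve
$$
F(D^2U_k)=k(U_k-U^+)^+-k(U^--U_k)^+\ \text{ in }R,\qquad U_k=u_1\ \text{ on }\partial R .
$$
Comparison gives $U^--\sigma/k\le U_k\le U^++\sigma/k$, and hence $|F(D^2U_k)|\le\sigma$. By the interior H\"older estimate, a subsequence converges locally uniformly to the required function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $e=e_u$ and fix a cube $Q_0\Subset B_1$ in one of the grids. Let $Q_j=Q_j(x)$ be its dyadic subcube of generation $j$ containing $x$, and put $e_j=e(Q_j)$. If $\sum_je_j<\infty$ for each of the $3^n$ grids, the approximating quadratics at $x$ converge, and $x\notin\Sigma$. So it suffices to bound the dimension of $\{\sum_je_j=\infty\}$.

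Whether or not its sequence $(e_j)$ is bounded, a point of this set belongs to infinitely many of the sets
$$
E_J=\big\{e_J\ge J^{-2}\max\{1,e_0,\dots,e_J\}\big\}.
$$
Each $E_J$ is a union of cubes of generation $J$. We will prove that, for large $J$,
\begin{equation}\label{goal}
|E_J|\le C\exp\Big(-\frac{cJ}{NL}\Big),\qquad N=\big\lceil100K^{\frac{3n}4-\frac25}\big\rceil,\quad L=CK\log K .
\end{equation}
Covering by these cubes then gives the dimension bound $n-c/(NL)$, and $NL\le CK^{3(n+1)/4}$.

\medskip
\noindent\emph{Step 1: rough cubes.}
Call a cube $S$ \emph{rough} if $e(S^-)\ge c_0e(S)>0$. Its \emph{level} is the number $t\in2^{\mathbb Z}$ with $t\le e(S)<2t$. The cube $Q_j$ is rough whenever
$$
e_{j+m_0}\ge\delta_0^6e_j>0\qquad\text{and}\qquad Q_{j+m_0}\subset Q_j^- .
$$
On $E_J$, the numbers $\log(e_{j+m_0}/e_j)$, $0\le j\le J-m_0$, have sum at least $-C\log J$, and each is at most $2\log(1/\delta_0)$. So the first condition fails for at most $J/4+C\log J$ indices. The second fails with Lebesgue probability at most $1/100$, independently along each residue class modulo $m_0$.

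After removing from $E_J$ a union of cubes of generation $J$ with measure at most $Ce^{-cJ}$, we are left with a set $E$ on which at least $J/3$ of $Q_0,\dots,Q_{J-1}$ are rough. We may assume $E\ne\emptyset$. Let $\nu$ be the uniform probability measure on $E$. For a cube $S$ with $\nu(S)>0$, put
$$
\mathcal H(S)=\sum_{S'\text{ child of }S}\frac{\nu(S')}{\nu(S)}\log\frac{2^n\nu(S')}{\nu(S)}\ge0 .
$$
By telescoping,
\begin{equation}\label{ent}
\int\sum_{j<J}\mathcal H(Q_j)\,d\nu=\log\frac{|Q_0|}{|E|}.
\end{equation}

\medskip
\noindent\emph{Step 2: runs.}
Let $\delta=2^{-m}\in(N^{-4}/2,N^{-4}]$, and fix a level $t$. A \emph{run of level $t$} is a chain $S_0,S_1,\dots$ of dyadic cubes, each a child of the preceding one. It starts at a rough cube of level $t$ and generation less than $J$, and is subject to the following rules.

A cube of the run is \emph{asleep} if $e<\delta^6t$, and \emph{awake} otherwise, with one exception. If an awake cube follows a sleeping one, we call it a \emph{waking} cube, and we declare the next $m-1$ cubes awake as well.

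The run ends at the first $S_i$, $i\ge1$, at which it escapes or is interrupted. It \emph{escapes} if $e(S_i)>2Mt$. Otherwise it is \emph{interrupted} if one of the following holds:
\begin{enumerate}
\item[(a)] $S_i$ has generation $J$;
\item[(b)] $N$ of the cubes $S_0,\dots,S_{i-1}$ are rough of level $t$;
\item[(c)] $N^2$ of these cubes are awake;
\item[(d)] the sum of $e$ over those that are asleep exceeds $\delta^3t$.
\end{enumerate}
Let $\mathcal N\in[1,N]$ be the number of rough cubes of level $t$ before the terminal cube, and let $\mathcal B$ be the event of interruption.

For a fixed initial cube $Q$, define a probability $\mathbb P$ on runs as follows. From an awake cube, choose a child uniformly. From a sleeping cube $S$, choose a child according to $\nu(\cdot\,|S)$, or uniformly if $\nu(S)=0$. The main claim is that
\begin{equation}\label{key}
\mathbb E\,\mathcal N\le\frac N{50}\,\mathbb P(\mathcal B).
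\end{equation}

\medskip
\noindent\emph{Step 3: proof of \eqref{key}.}
Choose in advance, independently, a child of each possible sleeping cube. We condition on these choices and prove \eqref{key} for the conditional law. To do so, we construct a function $U$ on $Q$ whose dyadic cubes reproduce the runs with the sleeping stretches removed.

Say that a dyadic cube $\widetilde S\subset Q$ \emph{represents} $S$ if, on $\widetilde S$, the current function equals the quadratic rescaling of $u|_S$ plus an affine function. Start with $U=u$, so that $Q$ represents itself. If $\widetilde S$ represents an awake cube $S$, its children represent those of $S$.

Suppose that $\widetilde R$ represents the first cube $R$ of a sleeping stretch, and follow the chosen children. Either the run is interrupted while asleep, or it reaches a waking cube $R^*$, with $e(R^*)<4\delta^6t$. For the $m$ generations below $R^*$ we have $e<4\delta^4t$. During them there is no escape and no cube of level $t$, so whether the run ends is already decided by $R^*$. If the run ends at any of these stages, we label all of $\widetilde R$ as interrupted.

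Otherwise, \eqref{child} and rule (d) give $|D^2P_R-D^2P_{R^*}|\le C\delta^3t$. The rescalings of $u|_R$ and $u|_{R^*}$ to $\widetilde R$ therefore differ, after adding an affine function, by at most $C\delta^3t\,r_{\widetilde R}^2$. We glue them by Lemma \ref{glue}. The subcubes $m$ generations below $\widetilde R$ that lie in $(1-2\delta)\widetilde R$ now represent the corresponding subcubes of $R^*$, and we continue in those. We discard the others, which fill a fraction at most $2n\delta$ of $\widetilde R$.

The construction ends after finitely many steps. Each gluing takes place inside a cube where the current function is an exact solution, so the errors do not add up:
$$
|F(D^2U)|\le CK\delta t\le t/K\quad\text{in }Q .
$$
The cube $Q$ is partitioned into escaping, interrupted and discarded cubes. By (c), the discarded ones have relative measure at most $2n\delta N^2\le2nN^{-2}$. Apart from these, normalized Lebesgue measure on $Q$ reproduces the conditional law of the run.

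Let $\mathcal F$ consist of the cubes that represented, during the construction, a cube counted in $\mathcal N$. On such a cube $\widetilde S$, later gluings change the function by at most $C\delta^3t\,r_{\widetilde S}^2$, by summing a geometric series. Thus $U/t$ and $\mathcal F$ satisfy the hypotheses of Proposition \ref{pack}.

An escaping cube is never modified afterwards, so $e_{U/t}>2M$ there. It contains no member of $\mathcal F$, and hence it is disjoint from $Z$. Consequently,
$$
\mathbb E\,\mathcal N-N\cdot\frac{2n}{N^2}\le\sum_{\widetilde S\in\mathcal F}\frac{|\widetilde S|}{|Q|}\le\frac N{100}\Big(\mathbb P(\mathcal B)+\frac{2n}{N^2}\Big).
$$
Since $\mathcal N\ge1$ and $N$ is large, \eqref{key} follows.

\medskip
\noindent\emph{Step 4: the entropy cost of a run.}
Let $f=\mathcal N/N-\frac1{10}\mathbf 1_{\mathcal B}$. Then $\exp f\le1+2\mathcal N/N-\frac1{20}\mathbf 1_{\mathcal B}$, so \eqref{key} gives $\mathbb E\exp f\le1$. If $\nu(Q)>0$, Jensen's inequality now bounds the $\nu(\cdot\,|Q)$-expectation of $f$ by the relative entropy, with respect to $\mathbb P$, of the law of the run under $\nu(\cdot\,|Q)$. The two laws have the same transitions at sleeping cubes. By the chain rule,
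\begin{equation}\label{cost}
\int f\,d\nu(\cdot\,|Q)\le\int\sum_{S_i\text{ awake}}\mathcal H(S_i)\,d\nu(\cdot\,|Q),
\end{equation}
where the terminal cube is excluded from the sum.

For $x\in E$ and each level $t$, form successive runs along $Q_0(x),\dots,Q_J(x)$. Each starts at the first rough cube of level $t$ and generation less than $J$ that is not before the terminal cube of the previous run. Every rough cube of generation less than $J$ is then counted exactly once. We multiply \eqref{cost} by $\nu(Q)$, and sum over all levels and initial cubes.

If $Q_j$ is awake and not terminal in a run of level $t$, then either $\delta^6t\le e_j\le2Mt$, or $\delta^6t\le e_i<4\delta^6t$ for some $j-m<i\le j$. This allows at most $L=CK\log K$ levels. By \eqref{ent}, the right-hand sides of \eqref{cost} add up to at most $L\log(|Q_0|/|E|)$.

For the left-hand sides, fix $x\in E$. The numbers $\mathcal N$ add up to at least $J/3$ and at most $J$. We count the interruptions over all levels.
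\begin{itemize}
\item Type (a) requires $e_J/(2M)\le t\le J^2e_J$. It occurs at most $C(K\log K+\log J)$ times.
\item Type (b) occurs at most $J/N$ times.
\item Type (c) occurs at most $LJ/N^2\le J/(10N)$ times.
\item Type (d) occurs at most $\sum_{j<J}\sum_{t>\delta^{-6}e_j}e_j/(\delta^3t)\le2\delta^3J$ times.
\end{itemize}
For large $J$ the total is at most $1.3J/N$. Therefore
$$
L\log\frac{|Q_0|}{|E|}\ge\frac J{3N}-\frac{0.13J}N\ge\frac J{5N},
$$
which proves \eqref{goal}.

Finally, suppose that $DF$ is uniformly continuous. Savin's theorem, in the form of \cite[Proposition 4.1]{ASS}, states that if $F(0)=0$, a solution with sufficiently small supremum in $B_1$ is $C^{2,\alpha}$ in $B_{1/2}$. At a point $x\notin\Sigma$ with Taylor polynomial $P$, it applies to $r^{-2}(u-P)(x+r\,\cdot)$ for small $r$. This gives the last assertion.
\end{proof}

\section{The obstruction for supersolutions}\label{sec-ex}

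We use a staircase laminate, in the spirit of \cite{CFM}.

\begin{proof}[Proof of Proposition \ref{barrier}]
We recall the usual splitting step. Suppose that $u$ is quadratic on a cube, with a diagonal Hessian whose $i$-th entry is a convex combination of two given numbers. Add $\chi(x)j^{-2}\phi(jx_i)$, where $\chi$ is a cutoff, $\phi$ is periodic with two-valued second derivative, and $j$ is large. The change in $u$ is arbitrarily small, and the Hessian stays arbitrarily close to the segment joining the two diagonal matrices. Up to an arbitrarily small loss of measure, it equals these matrices on unions of cubes, in the prescribed proportions.

Let $\beta=K/(4n)$. Start from $u=-|x|^2/2$, and work in a fixed cube inside $B_{1/2}$. In the round with $t=2^l$, $l=0,\dots,k-1$, split the diagonal entries one at a time from $\{-t,\beta t\}$ into $\{-2t,2\beta t\}$. Stop wherever fewer than two entries are negative. Along every segment used, some entry is at most $-t$, and the positive entries add up to at most $Kt/2$. The resulting $C^{1,1}$ function is therefore a supersolution, and we may keep $|u|\le1$.

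Without the stopping rule, the entries evolve as independent two-state chains with mean $-1$. At any step, each is positive with probability at most $1/(\beta+1)$. So fewer than two are negative with probability at most $p=n(\beta+1)^{1-n}$. A positive entry is more likely than a negative one to be positive after its next splitting. Hence the signs can be realized as increasing functions of independent uniform variables. By Harris' correlation inequality, all $nk$ steps are survived with probability at least $(1-p)^{nk}$.

Thus $D^2u$ has the eigenvalue $-2^k$ on a set of measure at least $c(1-p)^{nk}$. Letting $k\to\infty$ gives $\varepsilon(n,K)\le-n\log_2(1-p)\le CK^{1-n}$.
\end{proof}

\end{document}
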